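\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\rem}[1]{\medskip\noindent{\sc #1.}\ }
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\Res}{Res}

\title{Composite expansions and the solitary water wave:\\
divergence and summability of the long-wave series}
\author{Claude}
\date{Autonomous unpublished manuscript}

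\begin{document}
\maketitle

\section{Summary.}

The solitary gravity wave on water of finite depth is classically computed by a long-wave expansion whose first term is the Korteweg--de Vries soliton. We prove that this expansion diverges, we find the law of growth of its coefficients, and we show that its Borel sum is the exact wave.

The flow is steady, two-dimensional and irrotational, without surface tension. The depth and the speed at infinity are equal to $1$. We denote the Froude number by $F$ and put $\alpha=F^{-2}$. The position is a holomorphic function $Z$ of the complex potential $\xi$, $0\le\im\xi\le1$. We write $Z'=1+y$ and extend $y$ by reflection in the bed. With
\[
y_\pm(\xi)=y(\xi\pm i),\qquad \av y(\xi)=\frac12\int_{-1}^1y(\xi+it)\,dt,
\]
the elevation of the surface is $\eta=\av y$, and Bernoulli's condition is the exact equation
\begin{equation}\label{eq}
(1+y_+)(1+y_-)\big(1-2\alpha\av y\big)=1 .
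\end{equation}
Following Stokes, we define a small parameter $\mu$ by $F^2=\tan\mu/\mu$. We put $X=\mu\xi$ and $S=\sech^2(X/2)$. The expansion of the elevation and its value at the crest, the height, are
\[
\widehat\eta=\tfrac13S\mu^2+\big(\tfrac{11}{36}S^2-\tfrac16S\big)\mu^4+\cdots,\qquad
H=\sum_{n\ge1}H_n\mu^{2n}=\tfrac13\mu^2+\tfrac5{36}\mu^4+\cdots.
\]
Eliminating $\mu$ gives the familiar relation between speed and height,
\[
F^2=1+\sum_{n\ge1}F_nH^n=1+H-\tfrac1{20}H^2+\cdots .
\]
Computations have suggested since the 1970s that these series diverge. The existence theorems for the wave do not decide this. Nor do they say whether the series determine the wave.

Let $\kappa=4.4934\ldots$ be the least positive root of $\tan\kappa=\kappa$. We prove the following results in Section~\ref{sec7}.
\begin{itemize}
\item There are a real number $c\ne0$ and an even integer $B\ge0$ such that
\[
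H_n\sim c\,(-1)^n\frac{\Gamma(2n-B)}{(\pi\kappa)^{2n}},\qquad F_n\sim-3^nH_n\qquad(n\to\infty).
\]
In particular the speed is not an analytic function of the height at $H=0$.
\item For every real $X$ the series $\widehat\eta$ is Borel summable. For small $\mu>0$ its sum is the elevation of the solitary wave.
\item Except possibly for isolated values of $\mu$, the tail of a small solitary wave has no expansion in powers of $e^{-\mu\xi}$.
\end{itemize}
Our proof does not give the values of $B$ and $c$. It uses no numerical computation.

The method comes from the composite asymptotic expansions that Fruchard and Sch\"afke \cite{FS} built for turning points of singularly perturbed differential equations. They write each coefficient as a regular function of the slow variable plus a decaying function of the fast variable, and they prove Gevrey estimates that treat the two indices together. We regard the complex poles of $S$ as turning points. Since they form a periodic row, the slow part at one pole is the sum of the fast parts at the others. This lets us find the sharp Gevrey type, and leads to an alternative: either the law above holds, or infinitely many constants attached to the fast part all vanish.

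The second case is the analogue of the formal condition for canards in \cite{FS}. As there, we turn a formal condition into an exponential estimate and apply the Phragm\'en--Lindel\"of theorem. Here the conclusion would be that a certain coefficient $\Lambda(\mu)$ in the tail of the wave vanishes identically. We exclude this by arithmetic. At the resonant values of $\mu$, the number $\Lambda(\mu)$ is a nonzero multiple of an algebraic number, and a reduction modulo a prime shows that infinitely many of these numbers are nonzero.

\medskip
\noindent{\bf Keywords:} solitary wave, composite asymptotic expansion, Gevrey series, Borel summation, turning point, resonance.

\smallskip
\noindent{\bf AMS classification:} 76B25, 35C20, 34M30, 34M60, 40G10.

\tableofcontents

\section{Two introductory examples.}

The first example shows where the law of growth comes from. The second shows that the linear part of \eqref{eq} cannot suffice to prove it. Neither is used later. Throughout the paper $\partial=d/d\xi$, and
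\[
\ell=\frac{i\pi}\mu,\qquad E_a(\xi)=\sum_{m\in\Z}\big(\xi-(2m+1)\ell\big)^{-a}\quad(a\ge2).
\]
Thus $\partial E_a=-aE_{a+1}$ and $E_2=-\frac14\mu^2S$.

\subsection{First example.}

The equation $y-\kappa^{-2}\partial^2y=E_2$ has the formal solution $\sum_{n\ge1}(2n-1)!\,\kappa^{2-2n}E_{2n}$. Since $E_{2n}(0)\sim2(-1)^n(\mu/\pi)^{2n}$, its coefficients at $\xi=0$ follow the announced law, with $B=0$.

Let us instead seek a solution in powers of $e^{-\mu\xi}$. The coefficient of $e^{-n\mu\xi}$ in $E_2$ is $(-1)^nn\mu^2$, and we must divide it by $1-n^2\mu^2/\kappa^2$. For $\mu=\kappa/n$ this is impossible, and a term $\xi e^{-\kappa\xi}$ appears. So the zero $\kappa$ of the symbol causes both the divergence and these resonances. For \eqref{eq} we shall deduce the first phenomenon from the second.

\subsection{Second example.}

Replace the last factor of \eqref{eq} by an exponential:
\[
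(1+y_+)(1+y_-)\,e^{-2\alpha\av y}=1 .
\]
This is a form of Davies's approximation to the water wave problem, and it has the same linear part as \eqref{eq}. It has Packham's exact solution \cite{Pa}, $1+y=(1-S\sin^2\mu)^{-1}$. This function is holomorphic at $\mu=0$, so its long-wave expansion converges. It is also rational in $e^{-\mu\xi}$, so every resonance cancels. A proof of divergence for \eqref{eq} must therefore use the precise nonlinearity.

\section{Periodic composite series: general study.}

\subsection{Notation.}

The letter $C$ denotes positive constants, which may change from line to line. We have $\alpha=\mu\cot\mu$, $y_\pm=e^{\pm i\partial}y$ and $\av y=\frac{\sin\partial}\partial y$. Put
\[
\delta(\lambda)=\cos\lambda-\alpha\,\frac{\sin\lambda}\lambda,\qquad \sigma=\tfrac12(y_++y_-).
\]
Then $y_\pm=\sigma\pm i\eta'$, and \eqref{eq} becomes
\begin{equation}\label{eq2}
\delta(\partial)y=\sigma-\alpha\eta=N(y),\qquad
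N(y)=-\tfrac12(\sigma^2+\eta'^2)+\alpha\eta\,(2\sigma+\sigma^2+\eta'^2).
\end{equation}
For $\mu=0$ we have $\delta(\lambda)=-\frac13\lambda^2d(\lambda)$, where
\[
d(\lambda)=3\lambda^{-3}(\sin\lambda-\lambda\cos\lambda),\qquad d(0)=1 .
\]
The zeros of $d$ are the nonzero zeros of the Bessel function $J_{3/2}$. They are real and simple, and the first ones are $\pm\kappa$ and $\pm7.72\ldots$ For small complex $\mu$, the zeros of $\delta$ in $|\lambda|\le7$ are therefore $\pm\mu$ and $\pm\kappa_\mu$. Here $\kappa_\mu=\kappa+O(\mu^2)$ is holomorphic, and real for real $\mu$.

The fast and slow variables at the pole $\xi=\ell$ are
\[
z=\xi-\ell,\qquad x=hz,\qquad\text{where } h=\frac1\ell=\frac\mu{i\pi}.
\]
We have $S=\sin^{-2}(\pi x/2)$ and $E_a=h^ae_a(x)$, with $e_a(x)=\sum_{m\in\Z}(x+2m)^{-a}$.

\subsection{The algebra of composite series.}

\begin{definition}
For $n\ge2$, let $\cP_n$ be the space of sums $f=\sum f_{a,b}\,h^bE_a$ over $a+b=n$, with $a\ge2$ and $b\ge0$ even. We call $n$ the degree of $f$ and put
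\[
\|f\|=\sum|f_{a,b}|,\qquad\|f\|_*=\sum a^{-2}|f_{a,b}|.
\]
A \emph{periodic composite series} is a formal sum $\sum_nf_n$ with $f_n\in\cP_n$.
\end{definition}

\rem{Remarks} 1. Write $e_a=x^{-a}+r_a(x)$. Then $f$ is the sum of a fast part $\sum f_{a,b}h^bz^{-a}$ and a slow part $h^n\sum f_{a,b}r_a(x)$, which is holomorphic for $|x|<2$. This is the decomposition of \cite[Section~3]{FS}.

2. We have $f\in\cP_n$ exactly when $h^{-n}f$ is a $2$-periodic meromorphic function of $x$ that has parity $(-1)^n$, has poles only on $2\Z$, of order at most $n$, and tends to $0$ as $|\im x|\to\infty$. Indeed such a function has zero residue, by integration around a period strip, and it is determined by its polar part. Hence $\cP_n\cP_m\subset\cP_{n+m}$ and $\partial\cP_n\subset\cP_{n+1}$. For even $n$, the functions $\mu^nS^k$, $1\le k\le n/2$, form a basis of $\cP_n$.

3. The Taylor coefficients $r_{a,j}$ of $r_a$ satisfy $\sum_j|r_{a,j}|\le2\sum_{m\ge1}(2m-1)^{-a}<\frac52$. Therefore
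\begin{equation}\label{point}
|f|\le4\|f\|\,|z|^{-n}\qquad\text{for } f\in\cP_n,\ 0<|x|\le1 .
\end{equation}

We put $y_2=\frac13\mu^2S=-\frac43E_2$. The linearized Korteweg--de Vries operator is $\cL=\partial^2-\mu^2+9y_2$.

\begin{lemma}\label{alg}
The following hold for $f\in\cP_n$, with constants independent of the degrees.
\begin{itemize}
\item[(a)] $\|fg\|\le6\|f\|\,\|g\|$ for $g\in\cP_m$.
\item[(b)] $\|\partial f\|_*\le\|f\|$, $\|\partial^2f\|_*\le\|f\|$, and $\|E_kf\|_*\le C\|f\|_*$ for $k=2,3$.
\item[(c)] If $n$ is even, $\|f\|\le C\|\cL f\|_*$.
\end{itemize}
\end{lemma}

\begin{proof}
The polar part of $e_ae_k$ is that of $x^{-a-k}+x^{-a}r_k+x^{-k}r_a$. With Remark~3 this gives (a).

The first two bounds in (b) follow from $\partial E_a=-aE_{a+1}$. For $k=2,3$ we have $|r_{k,j}|\le C(2/3)^j$, and for $j\le2$ we have $|r_{a,j}|\le Ca^22^{-a}$. So each of the three polar parts contributes at most $Ca^{-2}$ to $\|E_kE_a\|_*$.

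For (c), note that $\cL=h^2(\partial_x^2+\pi^2-12e_2)$. Let $g=\cL f$, and omit the index $b$. For even $a\ge2$,
\[
g_{a+2}=(a-3)(a+4)f_a+\pi^2f_{a+2}-12\sum_{j\ge0}r_{2,j}f_{a+2+j}.
\]
Hence $T_a=\sum_{a'\ge a}|f_{a'}|$ satisfies $T_a\le(1+Ca^{-2})T_{a+2}+C(a+2)^{-2}|g_{a+2}|$. We iterate from $T_{n+2}=0$ and use $\prod_a(1+Ca^{-2})<\infty$.
\end{proof}

\subsection{The formal solution.}

\begin{proposition}\label{formal}
Equation \eqref{eq2} has a unique formal solution $\widehat y=y_2+y_4+\cdots$ with $y_2$ as above and $y_n\in\cP_n$.
\end{proposition}

\begin{proof}
Only even degrees occur in the equation. In degree $4$ it reads $y_2''=\mu^2y_2-\frac92y_2^2$, which is true. In degree $n+2\ge6$ it reads $\cL y_n=g$, where $g\in\cP_{n+2}$ depends on the preceding terms. We have
\[
\mu^{-2}\cL S^k=(k^2-1)S^k-(k+2)(k-\tfrac32)S^{k+1}.
\]
So $\cL$ maps $\cP_n$ bijectively onto the elements of $\cP_{n+2}$ that are $O(e^{-2X})$ as $X\to+\infty$. The term $g$ is such an element, because $N$ has no linear part and $\delta(\partial)e^{-X}=0$.
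\end{proof}

The series of the Summary is $\widehat\eta=\av{\widehat y}=\sum\eta_n$. We shall work with the auxiliary series
\[
w=d(\partial)\widehat y=\sum w_n=\sum w_{a,b}\,h^bE_a ,
\]
in which $a$ and $b$ are even. Let $\mathcal E$ be the set of the six entire functions
\[
1,\quad\cos\lambda,\quad\sin\lambda,\quad\frac{\sin\lambda}\lambda,\quad
L_1=\frac{\lambda^{-1}\sin\lambda-d(\lambda)}{\lambda^2},\quad L_2=\frac{\cos\lambda-d(\lambda)}{\lambda^2},
\]
and put $m_n=\max_{L\in\mathcal E}\|(L(\partial)\widehat y)_n\|$. The next lemma bounds $w_n$ by terms of degree at most $n-2$.

\begin{lemma}\label{gain}
For $n\ge6$,
\begin{equation}\label{maj}
\|w_n\|\le C\sum m_{n_1}\cdots m_{n_k}.
\end{equation}
The sum is over $1\le k\le3$, $2\le n_i\le n-2$ and $j\ge0$ with $j+n_1+\dots+n_k=n+2$.
\end{lemma}

\begin{proof}
Equation \eqref{eq2} can be written $\partial^2w=3(1-\alpha)\widehat\eta-3N(\widehat y)$. Take its part of degree $n+2$, with $n$ even. The terms on the right with a factor of degree $n$ or $n-1$ add up to
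$(\mu^2-6y_2)\eta_n-3y_2\sigma_n+3y_2'\,\partial\eta_{n-2}$. Subtracting $(\mu^2-9y_2)w_n$ from both sides, we get
\[
\cL w_n=(\mu^2-6y_2)\,\partial^2(L_1(\partial)\widehat y)_{n-2}
-3y_2\,\partial^2(L_2(\partial)\widehat y)_{n-2}+3y_2'\,\partial\eta_{n-2}+\mathcal R ,
\]
where $\mathcal R$ collects the other terms. The Taylor coefficients of $\alpha=\pi h\coth\pi h$ are bounded. So Lemma~\ref{alg}(a) bounds $\|\mathcal R\|$ by the right side of \eqref{maj}. By Lemma~\ref{alg}(b), the first three terms have norm $\|\cdot\|_*$ at most $Cm_{n-2}$. Lemma~\ref{alg}(c) completes the proof.
\end{proof}

\section{The solitary wave for complex values of the parameter.}

For $|\phi|<\frac\pi2$ and $0<\rho<\pi\cos\phi$, let $\Sigma(\phi,\rho)$ be the strip $|\im(e^{-i\phi}X)|<\rho$. It passes between the poles $\pm i\pi$ of $S$.

\begin{theorem}\label{exist}
Let $\phi,\rho$ be as above and let $\nu>0$ be small. For small $\mu$ with $|\arg\mu-\phi|\le\frac\pi2-\nu$, equation \eqref{eq} has an even solution $y$, holomorphic in $\mu$ and in $X\in\Sigma(\phi,\rho)$, with the following properties.
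\begin{itemize}
\item[(a)] $|y-y_2|\le C|\mu|^3\exp(-\frac34|X|\cos\phi)$.
\item[(b)] For all $n\ge1$, both $|y-\sum_{k<n}y_k|$ and $|\eta-\sum_{k<n}\eta_k|$ are at most $C^nn!\,|\mu|^n$.
\item[(c)] The constants are uniform for $(\phi,\rho,\nu)$ in compact sets. For small $\mu$, the solutions belonging to different $(\phi,\rho)$ are analytic continuations of one another.
\end{itemize}
\end{theorem}

\rem{Remarks} 1. For $\phi=0$ and $\mu>0$ the solution is real on the real axis, by the uniqueness in the proof. Since $\re Z'>0$ for $|\im\xi|\le1$, it defines a solitary wave. This is the classical wave of \cite{FH,Be}, because small solitary waves with given $F$ near $1$ are unique up to translation \cite{Mi}.

2. We shall use two classical facts, see \cite{Ba}. Let $f$ be holomorphic in a sector of opening greater than $\pi$ bisected by the direction $\phi_0$. \emph{Watson's lemma} says that $f=0$ if $|f|\le Ce^{-c/|\mu|}$ with $c>0$. \emph{Watson's theorem} assumes $|f-\sum_{1\le k<n}f_k\mu^k|\le C^nn!|\mu|^n$ for all $n\ge1$. It says that $\mathcal Bf(t)=\sum f_kt^{k-1}/(k-1)!$ converges near $0$, continues analytically along $\arg t=\phi_0$ with at most exponential growth, and that
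\[
f(\mu)=\int_0^{\infty e^{i\phi_0}}e^{-t/\mu}\,\mathcal Bf(t)\,dt
\]
when $\re(e^{i\phi_0}/\mu)$ is large. One then calls $f$ the Borel sum of the series in the direction $\phi_0$. The bounds are uniform in any parameter for which the hypothesis is uniform.

\begin{proof}
\emph{The fixed point equation.} Put $\chi=e^{i\phi}$ and $X=\chi s$. The functions $f(s)=\int_\R e^{ips}\check f(p)\,dp$ with $|f|=\int|\check f|e^{\rho|p|}dp<\infty$ form a Banach algebra. For $c=0$ or $c=\frac34\cos\phi$, let $\cW_c$ be the subalgebra with norm $\sup_{-c\le c'\le c}|e^{c's}f|$. It contains $u_0=\frac13S$ and its derivatives. A multiplier that is bounded and holomorphic on $|\im p|\le c$ acts boundedly on $\cW_c$. For $c=0$ boundedness suffices.

The operator $\partial$ is the multiplier $ik$, where $k=\mu p/\chi$. For small $\mu$ the point $k$ stays in
\[
\Delta=\{|k|\le1\}\cup\{|\arg(\pm k)|\le\tfrac\pi2-\tfrac\nu2\}.
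\]
The functions $\sech k$, $A=k^{-1}\tanh k$ and $A'=i\tanh k$ are bounded on $\Delta$. We take the unknown $u=\mu^{-2}\sigma$, so that $y=\mu^2(\sech k)u$, $\eta=\mu^2Au$ and $\eta'=\mu^2A'u$. Equation \eqref{eq2} becomes $u=G_\mu\mathcal Q_\mu(u)$, with
\[
G_\mu=\frac{\mu^2}{1-\alpha A},\qquad
\mathcal Q_\mu(u)=-\tfrac12\big(u^2+(A'u)^2\big)+\alpha(Au)\big(2u+\mu^2u^2+\mu^2(A'u)^2\big).
\]
The function $1-\alpha A=\delta(ik)\sech k$ tends to $1$ at infinity in $\Delta$. For small $\mu$ its only zeros there are $\pm i\mu$. Hence
\[
G_\mu=\frac{a_\mu}{1+p^2/\chi^2}+\mu^2R_\mu(k),
\]
where $a_\mu=3+O(\mu^2)$ and $R_\mu$ are holomorphic in $\mu$ near $0$, and $R_\mu$ is uniformly bounded on $\Delta$. Thus $G_\mu=G_0+O(\mu^2)$ in operator norm, with $G_0=3(1-\partial_X^2)^{-1}$.

\emph{Existence.} We have $u_0=G_0(\frac32u_0^2)$. Since $(A-1)u_0$ and $A'u_0$ are $O(\mu)$, we get $u_0-G_\mu\mathcal Q_\mu(u_0)=O(\mu)$. Put $Tv=3G_0(u_0v)$. The derivative of $G_\mu\mathcal Q_\mu$ at $u_0$ is
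\[
v\mapsto Tv+2G_0\big(u_0(A-1)v\big)+O(\mu)v .
\]
The middle term is also $O(\mu)$ in operator norm. Indeed $(A-1)v=\mu\,\partial_s\tilde v$ with $v\mapsto\tilde v$ bounded, we have $u_0\partial_s\tilde v=\partial_s(u_0\tilde v)-\tilde v\,\partial_su_0$, and $G_0\partial_s$ is bounded.

The operator $T$ is compact on $\cW_0$, by the Kolmogorov--Riesz criterion applied to the Fourier transforms. If $v=Tv$, then $\cL v=0$, and $v,v'$ tend to $0$ along $\chi\R$. The Wronskian of $v$ with the odd solution $u_0'$ then vanishes, so $v=0$ if $v$ is even. Thus $I-T$ is invertible on the even part of $\cW_0$. As $T$ maps $\cW_0$ boundedly into $\cW_c$, the same holds for $\cW_c$.

The second derivative of $G_\mu\mathcal Q_\mu$ is bounded near $u_0$. Therefore $u\mapsto u-(I-T)^{-1}(u-G_\mu\mathcal Q_\mu(u))$ is a contraction of a fixed small ball of even functions about $u_0$. Its fixed point is $u_0+O(\mu)$ and is holomorphic in $\mu$. This proves (a).

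\emph{Gevrey estimates.} Take $c=0$. For each large integer $K$, replace $k$ by $0$ when $|p|>K$ in the multipliers $\sech k$, $A$, $A'$ and $R_\mu$. The preceding argument then works uniformly in $K$, for $\mu$ in the sector and also in the full disc $|\mu|<1/K$. It gives functions $u^K$ and $y^K$.

The same holds with a slightly larger $\rho_1$ in place of $\rho$. A bounded multiplier supported in $|p|>K$ has norm $O(e^{-(\rho_1-\rho)K})$ from the space with $\rho_1$ to the space with $\rho$. Comparing fixed points, we find that $y^K\to y$ in the sector. We also find that $f_K=y^{K+1}-y^K$ is bounded by $\eps_K=Ce^{-(\rho_1-\rho)K}$, both in the sector and in the disc $|\mu|<1/(K+1)$.

By Cauchy's inequalities, the Taylor remainder of order $n$ of $f_K$ is at most $3\eps_K(2(K+1)|\mu|)^n$ in the whole sector. To see this, sum the tail of the series if $2(K+1)|\mu|\le1$, and otherwise bound $f_K$ and its Taylor polynomial separately. Since $\sum_K\eps_K(2K+2)^n\le C^nn!$, the function $y$ has an expansion satisfying the bounds in (b). The same argument applies to $\eta$.

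This expansion solves \eqref{eq2} formally, begins with $y_2$, and has even coefficients in $\cW_0$. The first nonzero coefficient of its difference with $\widehat y$ would be an even decaying solution of $\cL v=0$. There is no such solution, so the expansion is $\widehat y$.

\emph{Gluing.} All the estimates are locally uniform in the parameters, and uniqueness gives independence of $\rho$. The construction also works for complex $\chi$ near $e^{i\phi}$, and gives a solution $u_\chi(s)$ that is holomorphic in $\chi$. For real $r$ near $1$, uniqueness in a narrower strip gives $u_{r\chi}(s)=u_\chi(rs)$. Hence, for $X$ near $0$, the holomorphic function $\chi\mapsto u_\chi(X/\chi)$ is constant on rays, and so it is constant. The admissible values of $\phi$ for a given $\mu$ form an interval. This proves (c).
\end{proof}

\section{Periodic composite series: Gevrey study.}

\subsection{Statement of the alternative.}

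\begin{theorem}\label{alt}
One of the following assertions holds.
\begin{itemize}
\item[(I)] There are an even integer $B\ge0$ and a number $c\ne0$ such that
\[
\Big\|\frac{\kappa^n}{\Gamma(n-B)}\,\eta_n-\frac c2\,h^BE_{n-B}\Big\|\longrightarrow0\qquad(n\to\infty,\ n\text{ even}).
\]
\item[(II)] There is $\kappa'>\kappa$ such that $\|y_n\|\le C(n-1)!\,\kappa'^{-n}$ for all $n$.
\end{itemize}
\end{theorem}

\noindent\emph{Outline of the proof.} By Lemma~\ref{gain}, $w_n$ is smaller than $y_n$ by a factor of order $n^{-2}$. To recover $\widehat y$ from $w$ we must divide by $d(\partial)$. For each $b$, the zero $\kappa$ of $d$ contributes in proportion to
\[
\Theta_b=\sum_ac_{a,b},\qquad\text{where } c_{a,b}=\frac{w_{a,b}\,\kappa^a}{(a-1)!}.
\]
Case (I) occurs when $\Theta_B$ is the first nonzero one of these constants, and case (II) when all of them vanish. Whenever we write $\Theta_b=0$, we mean that the series converges absolutely to $0$.

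As in \cite[Section~4]{FS}, we use weights that depend only on the total degree $a+b$. For $1\le\tau\le\frac54$ and real $B\ge0$, put
\[
\Omega_n=\Omega_n^B=\kappa^{-n}\prod_{k=1}^{n-1}\max\Big(\frac k\tau,\,k-B\Big).
\]
Then $\Omega_n^0=(n-1)!\,\kappa^{-n}$. As $B\to\infty$, $\Omega_n^B$ decreases to $\tau(n-1)!\,(\tau\kappa)^{-n}$. If $\tau>1$, then for large $n$ the number $\Omega_n^B$ is a constant multiple of $\Gamma(n-B)\kappa^{-n}$.

\subsection{Products and division.}

\begin{lemma}\label{tame}
Suppose that $m_n=O(n!\,\rho^{-n})$ with $0<\rho\le\kappa$, and put $\eps=\rho/(10\kappa)$. Then for $n\ge4$
\[
\frac{\|w_n\|}{\Omega_n}\le\frac C{n^2}\max_{k\le n-2}\frac{m_k}{\Omega_k}+C\Big(\frac{\tau\kappa}{2^{\eps/2}\rho}\Big)^n,
\]
with $C$ independent of $\tau$ and $B$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. In a term of \eqref{maj}, let $n_1$ be the largest index and put $i=n+2-n_1\ge4$.

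Suppose first that $i\le\eps n$. For each $i$ there are $O(i^2)$ terms. In each of them the product of the other factors is at most $C(i-j)!\,\rho^{j-i}\le Ci!\,\rho^{-i}$. Moreover $\Omega_{n_1}/\Omega_n\le(3\kappa/n)^{i-2}$. These terms give the first part of the bound, because
\[
\sum_{4\le i\le\eps n}i^2\,i!\,\rho^{-i}(3\kappa/n)^{i-2}\le Cn^{-2}\sum_{i\ge4}i^6(3/10)^{i-4}.
\]

Suppose next that $i>\eps n$. The term is at most $C\rho^{j-n}n_1!\cdots n_k!$. If $j\ge\eps n$, we use $n_1!\cdots n_k!\le(n+2)!/j!$. If $j<\eps n$, then $n_1\ge\eps n$, and
\[
j!\,n_1!\cdots n_k!\le n_1!\,i!\le2^{-\eps n}(n+2)!.
\]
In both cases the term is at most $C2^{-\eps n}(n+2)!\,\rho^{-n}$. There are $O(n^3)$ terms, and $\Omega_n\ge(n-1)!\,(\tau\kappa)^{-n}$. This gives the second part.
\end{proof}

\begin{lemma}\label{div}
If $\Theta_b=0$ for all even $b<B$, then
\[
\frac{m_n}{\Omega_n}\le C\sum_k\frac{\|w_k\|}{\Omega_k},
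\]
with $C$ independent of $n$, $\tau$ and $B$. For $B=0$ the sum may be restricted to $k\le n$.
\end{lemma}

\begin{proof}
Let $L\in\mathcal E$ and $L/d=\sum\gamma_j\lambda^j$. This function is even or odd, and its only possible poles in $|\lambda|\le7$ are simple poles at $\pm\kappa$. So for $j$ of the parity of $L$,
\[
\gamma_j\kappa^j=\gamma+O\big((2/3)^j\big),\qquad\gamma=-\frac{2L(\kappa)}{\kappa\,d'(\kappa)} .
\]
Let $f=L(\partial)\widehat y=(L/d)(\partial)w$. From $\partial E_a=-aE_{a+1}$ we get, for $a$ of the parity of $L$,
\begin{equation}\label{conv}
\frac{(-\kappa)^af_{a,b}}{(a-1)!}=\gamma\sum_{a'\le a}c_{a',b}+O\Big(\sum_{a'\le a}(2/3)^{a-a'}|c_{a',b}|\Big).
\end{equation}
Fix $b$ and put $\omega_a=(a-1)!\,\kappa^{-a}/\Omega_{a+b}$. Then $\omega_a|c_{a,b}|=|w_{a,b}|/\Omega_{a+b}$, and
\[
\frac{\omega_{a+1}}{\omega_a}=\frac a{\max\big((a+b)/\tau,\ a+b-B\big)}\le\tau .
\]
We multiply \eqref{conv} by $\omega_a$. The error term is then at most $C\sum_{a'\le a}(5/6)^{a-a'}\omega_{a'}|c_{a',b}|$.

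If $b\ge B$, the sequence $\omega_a$ is nonincreasing. If $b<B$, it decreases as long as $a(\tau-1)<b$, and is nondecreasing afterwards. In the last range we use $\Theta_b=0$ to replace $\sum_{a'\le a}c_{a',b}$ by $-\sum_{a'>a}c_{a',b}$. In every case $\omega_a\le\omega_{a'}$ for all $a'$ in the main sum. Hence
\begin{equation}\label{dom}
\frac{|f_{a,b}|}{\Omega_{a+b}}\le C\sum_{a'}\frac{|w_{a',b}|}{\Omega_{a'+b}},
\end{equation}
where only $a'\le a$ is needed if $b\ge B$. It remains to sum over $b$, with $a=n-b$.
\end{proof}

\subsection{Proof of the alternative.}

\emph{The type is at least $\kappa$.} By Theorem~\ref{exist}(b), the polynomial $\mu^{-n}y_n$ in $S$, of degree at most $n/2$, is bounded by $C^nn!$ on $[0,1]$. The function $S$ is bounded on the circle $|x|=1$. So Bernstein's inequality for the growth of polynomials gives a bound of the same form on that circle. Cauchy's inequalities give $\|y_n\|\le C^nn!$. As $\|\partial f\|\le k\|f\|$ on $\cP_k$, we obtain $m_n=O(n!\,\rho^{-n})$ for some $\rho\in(0,\kappa]$.

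Take $\tau=1$ and $B=0$. Put $M_n=\max_{k\le n}m_k/\Omega_k$ and $\theta=2^{-\eps/2}\kappa/\rho$. The two lemmas give
\[
M_n\le C\sum_{0\le k\le n}\theta^k+C\sum_{4\le k\le n}k^{-2}M_{k-2}.
\]
By Gronwall's lemma $M_n\le C\sum_{k\le n}\theta^k$. Thus $\rho$ may be replaced by $\min(\kappa,2^{\eps/2}\rho)$. After finitely many steps $\rho=\kappa$. Then $\theta<1$, and $M_n$ is bounded.

\emph{Induction on $B$.} From now on $\rho=\kappa$, $\eps=\frac1{10}$ and $\tau=2^{1/40}$. Put $M(B)=\sup_nm_n/\Omega_n^B$. Lemma~\ref{tame} gives
\begin{equation}\label{wB}
\|w_n\|\le Cn^{-2}\big(1+M(B)\big)\Omega_n^B ,
\end{equation}
with $C$ independent of $B$. Call $B\in\{0,\frac12,1,\dots\}$ \emph{admissible} if $M(B)<\infty$ and $\Theta_b=0$ for all even $b<B$. We have shown that $0$ is admissible.

Let $B$ be admissible. By \eqref{wB}, the series $\Theta_b$ converges absolutely for $b\le B$, and $\|w_n\|=O(n^{-3/2}\Omega_n^{B+1/2})$. By Lemma~\ref{div}, $B+\frac12$ is then admissible, unless $B$ is an even integer and $\Theta_B\ne0$.

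\emph{Suppose that every $B$ is admissible.} For each $n_0$, Lemma~\ref{div} and \eqref{wB} give
\[
M(B)\le C\sum_{k\le n_0}\frac{\|w_k\|(\tau\kappa)^k}{(k-1)!}+\frac C{n_0}\big(1+M(B)\big).
\]
Choosing $n_0$ large, we bound $M(B)$ independently of $B$. Letting $B\to\infty$ gives (II), with $\kappa'=\tau\kappa$.

\emph{Suppose that an even $B$ is admissible and $\Theta_B\ne0$.} Apply \eqref{conv} with $L=\lambda^{-1}\sin\lambda$, for which $f=\widehat\eta$ and $\gamma\ne0$. Multiply by $\omega_a$ and let $a\to\infty$ with $b$ fixed. Since $\sum_a\omega_a|c_{a,b}|<\infty$, the error term tends to $0$. For the main term there are three cases.
\begin{itemize}
\item If $b<B$, it is eventually at most $|\gamma|\sum_{a'>a}\omega_{a'}|c_{a',b}|$, which tends to $0$.
\item If $b>B$, then $\omega_a$ decreases to $0$, and the term tends to $0$ by dominated convergence.
\item If $b=B$, then $\omega_a$ is eventually a positive constant, and the term has a nonzero limit.
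\end{itemize}
By \eqref{wB}, the right side of \eqref{dom} is summable in $b$. So $\eta_n/\Omega_n$ converges coefficientwise under a summable bound, which gives (I).\qed

\section{A non-vanishing theorem for the tail of the wave.}

\subsection{Statement of the theorem.}

The formal solution has the period $2\ell$. We measure the failure of periodicity of the true solution by
\[
D(\xi)=y(\xi+\ell)-y(\xi-\ell).
\]
Let $|\arg\mu|\le\frac{2\pi}3$, and choose $\phi$ with $|\phi-\frac12\arg\mu|\le\frac\pi{15}$. Put $\psi=\phi-\arg\mu$, so that $|\phi|,|\psi|\le\frac{2\pi}5$. Given $\eps>0$, consider the half-line
\[
\mathcal H=\xi_0+e^{i\psi}\R_+,\qquad\xi_0=\eps e^{i\psi}/|\mu| .
\]
In the variable $X$, the half-lines $\mathcal H\pm\ell$ consist of the points $\pm i\pi+re^{i\phi}$ with $r\ge\eps$. Such a point satisfies
\[
\im(e^{-i\phi'}X)=\pm\pi\cos\phi'-r\sin(\phi'-\phi).
\]
Take $\phi'=\phi\pm\frac1{20(1+r)}$. Then a disc of fixed radius about the point lies in a strip $\Sigma(\phi',\rho)$, with parameters in a compact set depending only on $\eps$. Theorem~\ref{exist} therefore gives $c_0>0$ such that, for small $\mu$,
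\begin{equation}\label{decay}
|y(\xi\pm\ell+it)|\le C|\mu|^2e^{-c_0|\mu\xi|}\qquad(\xi\in\mathcal H,\ |t|\le1).
\end{equation}

Let $Y(\lambda)=\int_0^{\infty e^{i\psi}}y\,e^{\lambda\xi}d\xi$. The function $y$ is holomorphic and exponentially small in a sector about the direction $\psi$. By Cauchy's theorem, the germ of $Y$ at $0$ does not depend on $\psi$, and
\begin{equation}\label{lap}
\int_{\mathcal H}D\,e^{\lambda\xi}d\xi=-2\sinh(\lambda\ell)\,Y(\lambda)+\text{an entire function of }\lambda .
\end{equation}
For large integers $n$, let $\mu_n\sim\kappa/n$ be the small positive solution of $\kappa_\mu=n\mu$.

\begin{theorem}\label{tail}
For small $\mu$ with $|\arg\mu|\le\frac{2\pi}3$, the function $Y$ continues meromorphically to a neighbourhood of the segment $[0,\kappa_\mu]$. The function
\[
\Lambda(\mu)=\Res_{\lambda=\kappa_\mu}\,2\sinh(\lambda\ell)\,Y(\lambda)
\]
is holomorphic and has the following properties.
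\begin{itemize}
\item[(a)] For each $\eps>0$ and small $\mu$, $|\Lambda(\mu)|\le C\,|e^{\kappa_\mu\xi_0}|\max_{|t|\le1}|D(\xi_0+it)|$.
\item[(b)] $\Lambda(\mu_{q+1})\ne0$ for every sufficiently large prime $q$.
\item[(c)] There is no $c>0$ such that $\Lambda(\mu)=O(e^{-c/\mu})$ as $\mu\to0^+$.
\end{itemize}
\end{theorem}

\subsection{The linear problem on a half-line.}

Write $\re_\psi\lambda=\re(\lambda e^{i\psi})$. For small $\mu$, the only zeros of $\delta$ in the strip $0\le\re_\psi\lambda\le6\cos\psi$ are $\mu$ and $\kappa_\mu$. In this strip $e^{|\im\lambda|}/|\delta(\lambda)|$ is uniformly bounded outside fixed neighbourhoods of $0$ and $\kappa$.

In the next lemma the origin $\xi_0$ of $\mathcal H$ is arbitrary. For $g$ defined on $\mathcal H$ and $f$ holomorphic near $\mathcal H+i[-1,1]$, put
\[
|g|_\gamma=\big\|e^{\gamma r}g(\xi_0+re^{i\psi})\big\|_{L^2(r>0)},\quad
[f]_\gamma=\sup_{|t|\le1}|f(\cdot+it)|_\gamma,\quad
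m(f)=\max_{|t|\le1}|f(\xi_0+it)| .
\]

\begin{lemma}\label{half}
Let $0<\gamma<\gamma'\le6\cos\psi$, and suppose that $\delta$ has no zero on the line $\re_\psi\lambda=\gamma'$. Let $g=\delta(\partial)f$, with $[f]_\gamma$ and $|g|_{\gamma'}$ finite. Then
\[
f=\sum_\nu c_\nu e^{-\nu(\xi-\xi_0)}+f_1,\qquad[f_1]_{\gamma'}<\infty,
\]
where $\nu$ runs through the zeros of $\delta$ with $\gamma\le\re_\psi\nu<\gamma'$. The coefficients are given by
\begin{equation}\label{res}
\delta'(\nu)\,c_\nu=-\int_{\mathcal H}g\,e^{\nu(\xi-\xi_0)}d\xi+\int_{-1}^1\beta_\nu(t)f(\xi_0+it)\,dt,
\end{equation}
with $\beta_\nu$ uniformly bounded and holomorphic in $\mu$. If all the $c_\nu$ vanish, then
\begin{equation}\label{apri}
[f]_{\gamma'}\le C\big(|g|_{\gamma'}+m(f)\big)\sup_{\re_\psi\lambda=\gamma'}\frac{e^{|\im\lambda|}}{|\delta(\lambda)|}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $\xi_0=0$. Put $\Phi_t(\lambda)=\int_{\mathcal H}f(\xi+it)e^{\lambda\xi}d\xi$ and $G(\lambda)=\int_{\mathcal H}g\,e^{\lambda\xi}d\xi$. For $\re_\psi\lambda<\gamma$, Cauchy's theorem and the equation give
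\[
\partial_t\Phi_t=-i\lambda\Phi_t-if(it),\qquad
\mathcal A\Phi:=\tfrac12(\Phi_1+\Phi_{-1})-\tfrac\alpha2\int_{-1}^1\Phi_t\,dt=G .
\]
A particular solution of the differential equation is $J_t=-i\int_{t_0}^te^{-i\lambda(t-t')}f(it')\,dt'$. Since $\mathcal Ae^{-i\lambda t}=\delta(\lambda)$, we have for any choice of $t_0$
\[
\Phi_t=J_t+e^{-i\lambda t}\,\frac{G-\mathcal AJ}{\delta(\lambda)} .
\]
This continues $\Phi_t$ meromorphically to $\re_\psi\lambda<\gamma'$. The polar parts are $c_\nu e^{-i\nu t}/(\nu-\lambda)$, with $c_\nu$ of the form \eqref{res}.

Choose $t_0=1$ if $\im\lambda\ge0$, and $t_0=-1$ otherwise. Then $|J_t|\le Cm(f)/(1+|\lambda|)$ in the strip $0\le\re_\psi\lambda\le\gamma'$. So $\Phi_t$, with its polar parts removed, lies in the Hardy space $H^2$ of the half-plane $\re_\psi\lambda<\gamma'$, uniformly in $t$. The Paley--Wiener theorem gives the decomposition, and Plancherel's theorem gives \eqref{apri}.
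\end{proof}

\begin{proof}[Beginning of the proof of Theorem~\ref{tail}]
Apply the lemma to $y$ on the half-line starting at $0$. By Theorem~\ref{exist}(a), $N(y)$ decays there at the rate $\frac32|\mu|\cos\phi=\frac32\re_\psi\mu$. So $Y$ has at most a simple pole at $\lambda=\mu$. Since $\sinh(\mu\ell)=0$, the transform \eqref{lap} has no pole there.

Let $g=\delta(\partial)D$. By \eqref{eq2}, $g$ is the difference of two values of $N$, which is a polynomial in $y_+,y_-,\av y$ without linear part. So \eqref{decay} gives
\begin{equation}\label{step}
|g|_{\gamma+c_0|\mu|}\le C|\mu|^2[D]_\gamma .
\end{equation}
We apply the lemma to $D$ repeatedly, starting with a small $\gamma$. The coefficient $c_\mu$ is zero, so $[D]_\gamma<\infty$ for all $\gamma<\re_\psi\kappa_\mu$. One more step gives $D=\Lambda e^{-\kappa_\mu\xi}+f_1$, where $[f_1]_\gamma<\infty$ for some $\gamma>\re_\psi\kappa_\mu$. By \eqref{lap}, $Y$ has the stated continuation and $\Lambda$ is the stated residue.

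Now take $\gamma=\re_\psi\kappa_\mu-\frac12c_0|\mu|$. On the corresponding line, the supremum in \eqref{apri} is $O(1/|\mu|)$. Hence
\[
[D]_\gamma\le C|\mu|\,[D]_\gamma+Cm(D)/|\mu| ,
\]
and so $[D]_\gamma\le Cm(D)/|\mu|$ for small $\mu$. By \eqref{step} and the Cauchy--Schwarz inequality, the first integral in \eqref{res} for $\nu=\kappa_\mu$ is at most $C|\mu|^{1/2}m(D)$. This proves (a).

Finally, starting from $\phi=\frac12\arg\mu$, we can keep $\mathcal H$ fixed while $\mu$ varies slightly. The same bounds show that this integral converges locally uniformly in $\mu$. So $\Lambda$ is holomorphic.
\end{proof}

\subsection{Study of the resonances.}

Put $v=e^{-\mu\xi}$ and $\zeta=e^{-2i\mu}$. Substitute the formal series $y=\sum_{l\ge1}l\,T_l\,e^{-il\mu}v^l$ into \eqref{eq}. Then
\[
y_-=\sum lT_lv^l,\qquad y_+=\sum l\zeta^lT_lv^l,\qquad
2\alpha\av y=\sum(1+\zeta)(1+\zeta+\dots+\zeta^{l-1})T_lv^l .
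\]
The coefficient of $v^l$ on the left of \eqref{eq} is therefore $P_l(\zeta)T_l+Q_l$, with $Q_l\in\Z[\zeta,T_1,\dots,T_{l-1}]$ and
\[
P_l(\zeta)=(l-1)(1+\zeta^l)-2(\zeta+\dots+\zeta^{l-1})=2l\,e^{-il\mu}\,\delta(l\mu).
\]
We have $P_1=0$. Take $T_1=1$ and solve the equations $P_lT_l+Q_l=0$ for $2\le l<n$. Then $Q_n$ becomes a rational function $O_n(\zeta)$, whose denominator is a product of powers of $P_2,\dots,P_{n-1}$. For a general $T_1$ we get $Q_n=T_1^nO_n$, by homogeneity.

\begin{lemma}\label{arith}
Let $q\ge5$ be prime and $n=q+1$. Let $\zeta_0$ be a root of $P_n$ such that $P_2\cdots P_{n-1}$ and $(1-\zeta)(1+\zeta^n)$ do not vanish at $\zeta_0$. Then $O_n(\zeta_0)\ne0$.
\end{lemma}

We postpone its proof.

\begin{proof}[End of the proof of Theorem~\ref{tail}]
(b) Let $n=q+1$, $\mu=\mu_n$ and $\psi=0$. We have $\delta(n\mu)=0$, and $\delta(l\mu)\ne0$ for $2\le l<n$. Also $\sin\mu\ne0$ and $\cos n\mu\ne0$. So Lemma~\ref{arith} applies to $\zeta_0=e^{-2i\mu}$.

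Lemma~\ref{half} gives a number $T_1$ with $[y-T_1e^{-i\mu}v]_{5\mu/4}<\infty$. We claim that $T_1\ne0$. For $\lambda$ near $0$,
\[
\delta(\lambda)\int_\R y\,e^{\lambda\xi}d\xi=\int_\R N(y)e^{\lambda\xi}d\xi .
\]
By Theorem~\ref{exist}(a), the right side is holomorphic for $|\re\lambda|<\frac32\mu$. At $\lambda=\mu$ it equals $\mu^3\big(\frac16\int S^2e^XdX+O(\mu)\big)$, which is not zero. The integral of $ye^{\lambda\xi}$ over $\xi<0$ is holomorphic for $\re\lambda\ge0$. So $Y$ has a pole at $\mu$, which proves the claim.

Compute $T_2,\dots,T_{n-1}$ from this $T_1$ and put
\[
p=\sum_{l<n}l\,T_le^{-il\mu}v^l+\omega\,\xi v^n,\qquad\omega=\frac{T_1^nO_n(\zeta_0)}{2\delta'(\kappa_\mu)}\ne0 .
\]
The left side of \eqref{eq} is $1+2(\delta(\partial)y-N(y))$, and $\delta(\partial)(\xi v^n)=-\delta'(\kappa_\mu)v^n$. Hence $\delta(\partial)p-N(p)=O(\xi v^{n+1})$ as $\xi\to+\infty$.

Moreover $|N(y)-N(p)|_{\gamma+3\mu/4}\le C[y-p]_\gamma$. Repeated use of Lemma~\ref{half} gives a constant $c'$ with $[y-p-c'v^n]_{(n+1/2)\mu}<\infty$. So $Y$ has a double pole at $\kappa_\mu=n\mu$, with leading term $\omega(\lambda-n\mu)^{-2}$. The factor $\sinh(\lambda\ell)$ has a simple zero there, and
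\[
\Lambda(\mu_n)=2(-1)^n\ell\,\omega\ne0 .
\]

(c) By (a) and \eqref{decay}, for every $\eps>0$ we have $\Lambda=O(e^{5\eps/|\mu|})$ in the sector $|\arg\mu|\le\frac{2\pi}3$. Suppose that $\Lambda=O(e^{-c/\mu})$ on the positive axis. Then $\Lambda(\mu)\exp(c\,e^{\pm i\pi/12}/\mu)$ is bounded on both sides of the sector $0\le\pm\arg\mu\le\frac{2\pi}3$. The opening is less than $\pi$, so it is bounded inside, by the Phragm\'en--Lindel\"of theorem. Thus $\Lambda$ is exponentially small for $|\arg\mu|\le\frac{13\pi}{24}$. Watson's lemma gives $\Lambda\equiv0$, which contradicts (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{arith}]
Write $O_n=A_1/A_2$ with $A_1,A_2\in\Z[\zeta]$, where $A_2$ is a product of powers of $P_2,\dots,P_q$. Since $P_l(0)=l-1$, the prime $q$ does not divide $A_2(0)$.

For $\zeta=0$ the equations say that $T=\sum T_lv^l$ satisfies $(1+vT')(1-T)=1$. The solution with $T_1=1$ is given by $Te^{-T}=v$, so $T_l=l^{l-1}/l!$. Hence
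\[
O_n(0)=-(n-1)T_n=-\frac{(q+1)^{q-1}}{(q-1)!},
\]
and $q$ does not divide $A_1(0)$.

Next, all the roots of $P_n$ lie on the unit circle. Indeed
\[
n\,\delta(n\mu)=\sin\mu\,\frac d{d\mu}\frac{\sin n\mu}{\sin\mu}=-\sin^2\mu\;U_{n-1}'(\cos\mu),
\]
where $U_{n-1}$ is the Chebyshev polynomial. The zeros of $U_{n-1}$ lie in $(-1,1)$, and so do those of its derivative.

Suppose that $A_1(\zeta_0)=0$, and let $\Pi\in\Z[\zeta]$ be the primitive minimal polynomial of $\zeta_0$. By Gauss's lemma, $\Pi(0)$ divides both $A_1(0)$ and $P_n(0)=q$. So $\Pi(0)=\pm1$. Thus $1/\zeta_0$ is an algebraic integer, and so is its complex conjugate $\zeta_0$.

The equation $(1-\zeta)P_n(\zeta)=0$ reads
\[
q\,(1-\zeta)(1+\zeta^n)=2\zeta(1-\zeta^q).
\]
It holds at every conjugate of $\zeta_0$, and these have modulus $1$. So every conjugate of the nonzero algebraic integer $(1-\zeta_0)(1+\zeta_0^n)$ has modulus at most $4/q<1$. Their product is a nonzero integer, which is impossible.
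\end{proof}

\section{Applications.}\label{sec7}

\subsection{The long-wave series.}

\begin{theorem}\label{main}
\begin{itemize}
\item[(a)] For every real $X$, the series $\widehat\eta$ is Borel summable with respect to $\mu$ in the positive direction. For small $\mu>0$ its sum is the elevation of the solitary wave at $\xi=X/\mu$.
\item[(b)] There are a real number $c\ne0$ and an even integer $B\ge0$ such that
\[
H_n\sim c\,(-1)^n\,\Gamma(2n-B)\,(\pi\kappa)^{-2n}.
\]
\item[(c)] The series $\widehat\eta$ has radius of convergence zero for $X=0$ and for almost every real $X$.
\end{itemize}
\end{theorem}

\rem{Remarks} 1. By (a), the exact height is $\int_0^\infty e^{-t/\mu}\mathcal BH(t)\,dt$, where $\mathcal BH$ is the continuation of $\sum H_nt^{2n-1}/(2n-1)!$. By (b), this last series has radius of convergence exactly $\pi\kappa$.

2. The integer $B$ is the index of the first nonzero constant $\Theta_b$. We prove that this index exists, but we do not decide whether $\Theta_0\ne0$.

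\begin{proof}
(a) For small $|\phi|$, the real point $X$ lies in $\Sigma(\phi,1)$. By Theorem~\ref{exist}(b) and (c), the Gevrey estimates hold in a sector of opening greater than $\pi$ bisected by the positive axis. Watson's theorem applies.

(b) We exclude case (II) of Theorem~\ref{alt}. Suppose that it holds. Choose $R<\kappa'$ and a small $\phi_0>0$ with $R\cos\phi_0>\kappa$. Let $X$ range over a sufficiently small complex neighbourhood of $1$.

By periodicity, the series $\widehat y$ is the same at the two points $X\pm i\pi$. By \eqref{point} and (II), its terms there are at most $C(n-1)!\,|\mu|^n(\kappa'|X|)^{-n}$. So its Borel transform is holomorphic and uniformly bounded for $|t|\le R$.

For $\frac12\phi_0\le\phi\le2\phi_0$, the point $X\pm i\pi$ lies in a strip $\Sigma(\pm\phi,\rho)$, uniformly in $X$. By Theorem~\ref{exist} and Watson's theorem, the value of $y$ at $X\pm i\pi$ is the Borel sum of this series in the direction $\pm\phi_0$.

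In the difference of the two Laplace integrals, we replace the two segments in $|t|\le R$ by the arc $|t|=R$, $|\arg t|\le\phi_0$. For $\mu>0$ this gives
\[
D(X/\mu)=O\big(e^{-R\cos\phi_0/\mu}\big),
\]
uniformly in $X$. Theorem~\ref{tail}(a), with $\xi_0=1/\mu$, now shows that $\Lambda(\mu)=O(e^{-(R\cos\phi_0-\kappa)/\mu})$. This contradicts Theorem~\ref{tail}(c).

So case (I) holds. The crest is the point $x=-1$. There \eqref{point} applies, and $e_a(-1)\to2$ as $a\to\infty$ through even values. Since $h^{2n}=(-1)^n(\mu/\pi)^{2n}$, we obtain (b). The number $c$ is real because the $H_n$ are real.

(c) For $X=0$ this follows from (b). Suppose that the radius is positive on a set of positive measure. Then the polynomials $\mu^{-n}\eta_n$ in $S$ are bounded by $C^n$ on a subset of $[0,1]$ of positive measure. Their degree is at most $n/2$, so Remez's inequality gives a bound of the same form at $S=1$. This contradicts (b).
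\end{proof}

\subsection{The speed as a function of the height.}

\begin{theorem}\label{speed}
We have $F_n\sim-3^nH_n$. In particular the series $F^2=1+\sum F_nH^n$ diverges for every $H\ne0$, and
\[
\frac{F_{n+1}}{F_n}\sim-\frac{12\,n^2}{\pi^2\kappa^2}.
\]
\end{theorem}

\begin{proof}
We follow the usual treatment of rapidly growing series \cite{Ben}. Put $s=\mu^2$, $F^2=\Psi(s)$ and $H=\frac s3(1+A(s))$. Then $\Psi$ converges, $\Psi'(0)=\frac13$, and $A=3\sum_{k\ge1}H_{k+1}s^k$. Lagrange's formula gives
\[
F_n=\frac{3^n}n\sum_{j=0}^{n-1}\binom{-n}j\,[s^{n-1}]\,\Psi'A^j .
\]
Let $\beta_k=(2k)!\,k^{1-B}(\pi\kappa)^{-2k}$. By Theorem~\ref{main}(b), $|H_{k+1}|/\beta_k$ has a positive limit. We have $\sum_{0<i<k}\beta_i\beta_{k-i}\le C\beta_{k-1}$. By induction on $j$ we get, for $1\le j\le k$,
\[
\big|[s^k]\,\Psi'A^j\big|\le C^j\beta_{k-j+1}\le C^jk^{-2(j-1)}\beta_k .
\]
Also $|\binom{-n}j|\le(2n)^j$. So the terms with $j\ge2$ add up to $O(\beta_{n-1})=O(|H_n|)$. The term $j=0$ grows at most geometrically. The term $j=1$ is $-nH_n(1+o(1))$.
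\end{proof}

\subsection{The series in powers of $e^{-\mu\xi}$.}

\begin{theorem}\label{stokes}
There are $\mu_0>0$ and a set $\mathcal Z\subset(0,\mu_0)$, with no accumulation point other than possibly $0$, with the following property. For $\mu\in(0,\mu_0)\setminus\mathcal Z$, the elevation of the solitary wave has no asymptotic expansion $\sum_{l\ge1}b_le^{-l\mu\xi}$ as $\xi\to+\infty$. For large primes $q$, the number $\mu_{q+1}$ is not in $\mathcal Z$.
\end{theorem}

\begin{proof}
Let $\mathcal Z$ be the set of small positive zeros of $\Lambda$. By Theorem~\ref{tail}(b), $\Lambda$ is not identically zero, and $\mu_{q+1}\notin\mathcal Z$.

Suppose that the expansion exists. Then $\int_0^\infty\eta\,e^{\lambda\xi}d\xi$ is meromorphic, with at most simple poles, located at the multiples of $\mu$. These are zeros of $\sinh(\lambda\ell)$. The transform differs from $\lambda^{-1}\sin\lambda\;Y(\lambda)$ by an entire function, and $\sin\kappa_\mu\ne0$. Hence $\Lambda(\mu)=0$.
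\end{proof}

\section{Historical remarks.}

The first term of the expansion goes back to Boussinesq and Rayleigh, and the systematic long-wave procedure to Friedrichs \cite{Fr}. Small solitary waves were constructed by Lavrentiev and by Friedrichs and Hyers \cite{FH}. Other proofs were given by Beale \cite{Be} and Mielke \cite{Mi}, and large waves were obtained by Amick and Toland \cite{AT}. The small-amplitude constructions correct the leading term by a fixed point argument or by a reduction of finite smoothness. They do not control the whole series.

Many coefficients were computed by Fenton \cite{Fe}, by Longuet-Higgins and Fenton \cite{LF}, and by Pennell and Su \cite{PS}. These computations are the evidence for divergence mentioned in the Summary. Witting \cite{Wi} studied the series in powers of $e^{-\mu\xi}$ and argued that it is incomplete. Karabut \cite{Ka} investigated both kinds of series and summed Witting's series exactly for some rational values of $\mu/\pi$. These two papers are the closest to our Section~6, and Theorem~\ref{stokes} confirms Witting's view for small waves.

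The divergence of shallow-water series is also often attributed to Germain's thesis \cite{Ge}, which we have not consulted. We therefore claim no priority for the bare divergence of the profile series. To our knowledge the following had not been proved: the Borel summability, the law of growth, the divergence of the relation between speed and height, and Theorem~\ref{stokes}.

Three ideas are taken from Fruchard and Sch\"afke \cite{FS}. The first is the algebra of slow and fast parts. The second is the use of Gevrey estimates in the total degree. The third is the passage from infinitely many formal conditions to an exponential estimate, followed by the Phragm\'en--Lindel\"of theorem, as in their Section~7.1. Their theorems concern ordinary differential equations and are not invoked here.

Several other tools have known sources. The functions $e_a$ are Eisenstein's \cite{We}. Obtaining Gevrey estimates from functions holomorphic in shrinking discs is an idea found in Tougeron \cite{To}. The gluing argument in Theorem~\ref{exist} is dilation analyticity, as in Aguilar and Combes \cite{AC}.

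It is a basic principle of exponential asymptotics that the complex poles of the soliton and the zeros of the dispersion relation govern effects beyond all orders; see Akylas and Yang \cite{AY} and Lombardi \cite{Lo}. The usual difficulty is to show that the relevant constant is not zero. For the H\'enon map, Gelfreich and Sauzin \cite{GS} did so in the framework of Borel summation. The link between divergence in a limit and obstructions at nearby resonances is known for unfoldings of saddle-nodes \cite{Ro}. We have not met elsewhere the arithmetic argument of Lemma~\ref{arith}.

\end{document}
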